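\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{exa}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title[Denominators of word measures]{Free factors and the denominators of word measures on a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tuple of words in a free group induces a probability measure on tuples of elements of any finite group. Puder and Parzanchevski showed that the measures on the symmetric groups decide whether the tuple is part of a basis. We study these measures on the groups $G(\F_q)$, where $G$ is a fixed split reductive group other than a torus and $q$ runs over the powers of a fixed prime $p$. Let $N$ be the number of positive roots of $G$, and let $s$ be the rank of the smallest free factor containing the words. The $p$-part of the common denominator of the measure is at most $q^{Ns}$, and the exponent $Ns$ is shown to be optimal for every tuple. Hence the words lie in a proper free factor exactly when the order of the group always divides the sizes of all fibres of the word map. The same method shows that a tuple which is uniformly distributed on all the groups $G(\F_q)$ is part of a basis, and that a connected linear algebraic group has this property if and only if it is not solvable. The proof uses an ear decomposition of the Whitehead graph to construct a differential form that no power of the Cartier operator annihilates.
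\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper concerns the measures that words in a free group $F$ induce on finite groups of one fixed Lie type. If $F$ has rank $r$ and $S$ is a finite group, a $k$-tuple $\w$ of elements of $F$ defines a map $S^r\to S^k$. The \emph{word measure} is the image of the uniform measure under this map. It depends only on the orbit of $\w$ under $\operatorname{Aut}F$, and the basic problem is to recover properties of the orbit from it. For example, a \emph{primitive} word, that is, a member of a basis, is uniformly distributed on every $S$. Puder and Parzanchevski \cite{PP15} proved the converse using symmetric groups of unbounded degree. Gelander asked whether the single compact group $\mathrm U(2)$ is enough (see \cite[Section 6]{MP19}). We settle the form of this question in which the compact group is replaced by one algebraic group over a finite field, and we determine a finer invariant than primitivity. The question for $\mathrm U(2)$ itself is not decided here.

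Let $G$ be a split reductive group over $\F_p$ with $N\ge1$ positive roots. Let $s(\w)$ be the least rank of a free factor of $F$ containing the entries of $\w$. Write $D_\w(q)$ for the $p$-part of the common denominator of the word measure on $G(\F_q)$. Our main result (Theorem~\ref{main.thm}) is the formula
\[
 \limsup_{q=p^e\to\infty}\ \frac{\log D_\w(q)}{\log q}\ =\ N\cdot s(\w),
\]
valid for every $\w$, every $G$ and every $p$. When $p$ is large, $D_\w(q)$ equals $q^{Ns(\w)}$ for infinitely many $q$. A theorem of Solomon \cite{Sol69} says that $|S|$ divides the size of the fibre of $S^r\to S^k$ over the identity whenever $k<r$. Our formula shows that $|S|$ divides the sizes of \emph{all} fibres, for all $S$, only when the words lie in a proper free factor (Corollary~\ref{div.cor}).

In Section~\ref{graph.sec} we reduce to a single word $w$ whose Whitehead graph is $2$-connected. An ear decomposition of this graph gives auxiliary words in which each generator occurs two times fewer than in $w$. In Section~\ref{form.sec} we use them to write down a top-degree form on the variety where $w$ takes values in the big Bruhat cell. Its leading term along a maximal torus is an eigenvector of the Cartier operator with nonzero eigenvalue, so no power of that operator kills the form (Proposition~\ref{form.prop}). Section~\ref{den.sec} converts this into a statement on numbers of points by means of Anderson's trace formula.

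Section~\ref{pres.sec} treats measure preservation. A tuple that is uniformly distributed on $G(\F_q)$, or on its quotient by the centre, for all large powers $q$ of $p$ is part of a basis (Theorem~\ref{pres.thm}). This applies to each untwisted family of finite simple groups of Lie type, in any fixed rank and characteristic. A connected linear algebraic group detects primitive words in this way exactly when it is not solvable (Theorem~\ref{solv.thm}). For $\SL_2$ it is enough to know the average number of fixed points on the projective line.

The theorem of \cite{PP15} was first obtained for $r=2$ by Puder \cite{Pud14}. Other proofs, through profinite completions, are due to Wilton \cite{Wil18} and to Garrido and Jaikin-Zapirain \cite{GJ23}. Ernst-West, Puder and Seidel \cite{EPS21} study word measures on $\GL_n(\F_q)$ with $q$ fixed and $n\to\infty$. None of these approaches keeps the rank bounded. In bounded rank many non-primitive words, the commutator among them, are asymptotically uniform (\cite{GS09}, \cite{LST19}), which is why we measure probabilities $p$-adically. The leading term of our form is built from the Frobenius splitting of the flag variety due to Mehta and Ramanathan \cite{MR85}. The idea of passing from a product of flag varieties to the group appears in Strickland's work on group compactifications \cite{Str87}.

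\section{Words and their Whitehead graphs}\label{graph.sec}

\subsection{Word measures}
Let $F=F_r$ be free on $x_1,\ldots,x_r$, and let $F_s$ be the subgroup generated by $x_1,\ldots,x_s$. For $\w=(w_1,\ldots,w_k)\in F^k$ and a finite group $S$, denote the word measure on $S^k$ by $\mu_{\w,S}$. An automorphism of $F$ permutes $\operatorname{Hom}(F,S)=S^r$, so applying it to the entries of $\w$ does not change $\mu_{\w,S}$. We may therefore assume that the entries lie in $F_s$, where $s=s(\w)$. It follows that
\begin{equation}\label{upper}
 |S|^{s(\w)}\,\mu_{\w,S}(g)\in\Z\qquad\text{for all $g\in S^k$.}
\end{equation}

\subsection{Whitehead graphs}
The elements $x_1^{\pm1},\ldots,x_s^{\pm1}$ are called \emph{letters}. Our graphs may have multiple edges but have no loops. If $w=a_1\cdots a_L$ is a nontrivial cyclically reduced word in these letters, its \emph{Whitehead graph} $W(w)$ has the $2s$ letters as vertices and one edge $\{a_j^{-1},a_{j+1}\}$ for each $j\in\Z/L$. The vertices $x_i$ and $x_i^{-1}$ both have degree $\ell_i(w)$, the number of occurrences of $x_i^{\pm1}$ in $w$.

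\begin{dfn}
A cyclically reduced word $w\in F_s$ is \emph{admissible} if $W(w)$ is connected, has no cut vertex, and has at least two edges.
\end{dfn}

We recall Whitehead's length formula (\cite{Whi36}; \cite[Proposition I.4.16]{LS77}). Suppose $E$ is a set of letters containing $a$ but not $a^{-1}$. Then $F_s$ has an automorphism that changes the length of every cyclic word $w$ by
\begin{equation}\label{whitehead}
 \#\{\text{edges of $W(w)$ with exactly one end in $E$}\}-\deg a .
\end{equation}
The next lemma is a standard consequence.

\begin{lem}\label{adm.lem}
Suppose the entries of $\w$ generate a nontrivial subgroup $H$, and set $s=s(\w)$. After applying an automorphism of $F$, we have $H\subset F_s$, and $H$ contains an admissible word of $F_s$. If $\w$ is a single non-primitive word, that word can itself be made admissible.
\end{lem}

\begin{proof}
We may assume $H\subset F_s$. Then $H$ lies in no proper free factor of $F_s$. Let $\Sigma$ consist of the nontrivial elements among the $w_i$ and the $w_iw_j$ with $i<j$. Apply an automorphism of $F_s$ that minimizes the total cyclic length of $\Sigma$. Let $W$ be the union of the Whitehead graphs of the cyclic reductions of the elements of $\Sigma$.

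Let $a$ be a letter, and let $E'$ be a component of $W-a$ that is joined to $a$ by an edge. If $a^{-1}\notin E'$, then (\ref{whitehead}) with $E=E'\cup\{a\}$ gives a shorter total length. Hence $a^{-1}\in E'$. It follows that $W$ has no cut vertex, and that each component of $W$ containing an edge is closed under inversion.

If $W$ were disconnected, we would get a nontrivial decomposition $F_s=A*B$ with each element of $\Sigma$ conjugate into $A$ or $B$. A finitely generated group acting on a tree has a fixed point if its generators and their pairwise products have fixed points \cite[I.6.5]{Ser80}. So $H$ would be conjugate into $A$ or $B$, which is impossible. Thus $W$ is connected. For a single non-primitive word, $W$ has at least two edges, and the last assertion follows after an inner automorphism.

In general, choose a maximal set $u_1,\ldots,u_m$ of pairwise non-commuting elements of $\Sigma$. Commuting elements are powers of a common element, so their Whitehead graphs agree up to the multiplicities of edges. Put $h=u_1^n\cdots u_m^n$. The cancellation between powers of two non-commuting elements is bounded independently of $n$. For large $n$, the cyclic reduction of $h$ therefore contains the square of the cyclic reduction of each $u_i$. Vertices adjacent in $W$ are then adjacent in its Whitehead graph. An inner automorphism now makes $h$ admissible.
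\end{proof}

\subsection{Removing ears}
For any reduced word $w=a_1\cdots a_L$ in $F_s$, let $\Gamma(w)$ be the graph on the letters and two further vertices $0,\infty$ with edges
\[
 \{0,a_1\},\ \{a_1^{-1},a_2\},\ \ldots,\ \{a_{L-1}^{-1},a_L\},\ \{a_L^{-1},\infty\}.
\]
For the empty word, $\Gamma(w)$ has the single edge $\{0,\infty\}$. We regard graphs as formal sums of edges.

\begin{lem}\label{ear.lem}
Let $w\in F_s$ be admissible. There are a reduced word $v_0$ and nontrivial cyclically reduced words $v_1,\ldots,v_m$, with $m\geq0$, that have the following properties.
\begin{enumerate}
\item[(i)] $\ell_i(v_0)+\cdots+\ell_i(v_m)=\ell_i(w)-2$ for $i=1,\ldots,s$.
\item[(ii)] The graph $\Gamma'=\Gamma(v_0)+W(v_1)+\cdots+W(v_m)$ satisfies
\[
 \Gamma'-\Gamma(w)=\sum_{j=1}^{2s}\big(\{b_j,c_j\}-\{b_j,h_j\}-\{h_j,c_j\}\big).
\]
Here $h_1,\ldots,h_{2s}$ is an ordering of the letters, and $b_j,c_j$ are distinct elements of $\{0,\infty,h_1,\ldots,h_{j-1}\}$.
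\end{enumerate}
\end{lem}

\begin{proof}
The graph $W(w)$ has neither a cut vertex nor a bridge. The graph $\Gamma(w)+\{0,\infty\}$ is obtained by subdividing one of its edges twice, so it is $2$-connected. By Whitney's theorem \cite{Whn32}, it can be built from the edge $\{0,\infty\}$ by successively adding \emph{ears}. An ear is a path with two distinct old endpoints whose edges and interior vertices are new.

Define $\Gamma'$ by replacing each ear in $\Gamma(w)$ by one edge joining its endpoints. This creates no loops. For an ear with consecutive vertices $d_0,d_1,\ldots,d_n,c$, the replacement adds the telescoping sum
\[
 \sum_{j=1}^n\big(\{d_{j-1},c\}-\{d_{j-1},d_j\}-\{d_j,c\}\big).
\]
Each letter is interior to exactly one ear. Ordering the letters as they appear gives the formula in (ii). It also shows that $x_i$ and $x_i^{-1}$ have degree $\ell_i(w)-2$ in $\Gamma'$, while $0$ and $\infty$ have degree $1$.

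For each $i$, choose a bijection between the edge-ends of $\Gamma'$ at $x_i$ and those at $x_i^{-1}$. Walk along the edges of $\Gamma'$ by the following rule: on arriving at a letter $a$, write it down and leave by the corresponding edge-end at $a^{-1}$. The edges fall into one walk from $0$ to $\infty$ and some closed walks. These spell the required words $v_0$ and $v_1,\ldots,v_m$.
\end{proof}

\section{A differential form attached to a word}\label{form.sec}

\subsection{Leading terms on the big cell}
Let $G$ be a split connected reductive group over $\F_p$ with $N\ge1$ positive roots. Fix opposite Borel subgroups $TU$ and $TU^-$, and let $G^\circ=U^-TU$ be the big cell. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots.

Let $\widetilde G$ be the simply connected cover of the derived group. We identify $U$ and $U^-$ with subgroups of $\widetilde G$. The irreducible $\widetilde G$-module $V$ of highest weight $\rho$ is self-dual. It therefore has a nondegenerate invariant bilinear form $(\,,)$, which is symmetric up to sign. Choose vectors $e_\pm$ of weights $\pm\rho$ with $(e_-,e_+)=1$.

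The scheme-theoretic centre of $\widetilde G$ acts on $V$ by scalars. Through the adjoint group we obtain a homomorphism $G\to\PGL(V)$. A matrix $M\in\GL(V)$ over the image of $x\in G$ will be called a \emph{lift} of $x$. Its adjoint $M^\dagger$ with respect to the form is a lift of $x^{-1}$, and depends linearly on $M$. Set
\[
 \Delta(M)=(e_-,Me_+),\qquad \nu(M)=(Me_-,Me_+).
\]
Since $\rho$ is regular, the Bruhat decomposition shows that $\Delta(M)\ne0$ if and only if $x\in G^\circ$. Given lifts $M_1,\ldots,M_s$ and a reduced word $w\in F_s$, let $w[M]$ be the product obtained by substituting $M_i$ for $x_i$ and $M_i^\dagger$ for $x_i^{-1}$. It is a lift of the value of $w$, and it is homogeneous of degree $\ell_i(w)$ in $M_i$.

For $x=u^-tu\in G^\circ$ we always use the lift
\begin{equation}\label{lift}
 M=u^-\,\hat t\,u,\qquad\text{for which }\ \nu(M)=t^{-2\rho}.
\end{equation}
Here $\hat t$ acts on the weight space $V_\lambda$ by $t^{\lambda-\rho}$. This makes sense because $\lambda-\rho$ is in the root lattice.

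The ring $A=\F_p[(G^\circ)^s]$ consists of polynomials in the root coordinates of the factors $U^-$ and $U$, with coefficients that are Laurent polynomials in the torus coordinates. Grade it by giving the root coordinates degree $0$, and a character $t_i^\chi$ of the $i$-th torus degree $\langle\chi,2\rho^\vee\rangle$. Let $A^-$ be the span of the monomials of degree $\le0$. For $f\in A^-$ let $\bar f$ be its component of degree $0$, which we call the \emph{leading term}. The map $f\mapsto\bar f$ is a ring homomorphism. It extends to the subring
\[
 \OO=\{f/g:\ f,g\in A^-,\ \bar g\ne0\}
\]
of the function field $K=\F_p(G^s)$.

To each vertex we attach a vector:
\[
 \xi_{x_i}=u_i^-e_+,\qquad \xi_{x_i^{-1}}=u_i^{-1}e_-,\qquad \xi_0=e_-,\qquad \xi_\infty=e_+ .
\]
For a letter $a$, the vector $\xi_a$ depends on its own set of $N$ root coordinates. These parametrize an open cell in the flag variety $\mathcal B$ of $\widetilde G$, which we map to $\mathbf P(V)$ as the orbit of the highest weight line. The pairing of two such lines is nonzero when the flags are opposite. Hence $(\xi_a,\xi_b)$ is a nonzero polynomial for any two distinct vertices $a,b$. For a graph $\Gamma$ put
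\[
 [\Gamma]=\prod_{\{a,b\}\in\Gamma}(\xi_a,\xi_b)\ \ne\ 0,
\]
which is defined up to sign.

\begin{lem}\label{lead.lem}
If $w$ is reduced, then $\Delta(w[M])$ lies in $A^-$ and has leading term $\pm[\Gamma(w)]$. If $w\ne1$ is cyclically reduced, then $\tr w[M]$ lies in $A^-$ and has leading term $\pm[W(w)]$.
\end{lem}

\begin{proof}
The entries of $\hat t$ have degree $\le0$. Its leading term is the projection $v\mapsto(e_-,v)e_+$. So the entries of $M_i$ and $M_i^\dagger$ lie in $A^-$, and
\[
 \overline{M_i}\,v=(\xi_{x_i^{-1}},v)\,\xi_{x_i},\qquad
 \overline{M_i^\dagger}\,v=\pm(\xi_{x_i},v)\,\xi_{x_i^{-1}} .
\]
Thus each letter $a$ contributes the operator $v\mapsto\pm(\xi_{a^{-1}},v)\,\xi_a$. Multiplying these operators of rank one gives both formulas.
\end{proof}

\subsection{The Cartier operator}
On a smooth variety over $\F_p$, the Cartier operator $C$ is an additive operator on regular forms of top degree. It commutes with restriction to open sets and satisfies $C(f^p\alpha)=fC(\alpha)$ (see \cite[Section 1.3]{BK05}). We need its expression in coordinates.

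Let $\varpi$ be the wedge product of the $dy$, for all root coordinates $y$ on $(G^\circ)^s$, and the $dz/z$, for all torus coordinates $z$. For any coordinate $z$, the field $K$ has the basis $1,z,\ldots,z^{p-1}$ over the subfield generated by $z^p$ and the other coordinates. Let $R_zf$ be the coefficient of $z^{p-1}$ in $f$ if $z$ is a root coordinate, and the coefficient of $1$ if $z$ is a torus coordinate. These operators commute. Their product $R$ takes values in $K^p$, and
\begin{equation}\label{cartier}
 C(f\varpi)=\tau(f)\,\varpi,\qquad\text{where }\ \tau(f)=(Rf)^{1/p}.
\end{equation}

\begin{lem}\label{comm.lem}
The operator $\tau$ preserves $\OO$, and $\overline{\tau(\varphi)}=\tau(\bar\varphi)$ for $\varphi\in\OO$.
\end{lem}

\begin{proof}
A monomial of degree $d$ is sent by $\tau$ to zero or to a monomial of degree $d/p$. This proves the assertion on $A^-$. The general case follows from $\tau(f/g)=\tau(fg^{p-1})/g$.
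\end{proof}

For a letter $a$, let $R_a$ be the product of the $R_y$ over the $N$ coordinates of $\xi_a$.

\begin{lem}\label{flag.lem}
For each letter $a$ there is a constant $\gamma_a\in\F_p^\times$ such that
\[
 R_a\Big(\big((\xi_b,\xi_a)(\xi_a,\xi_c)\big)^{p-1}\Big)=\gamma_a\,(\xi_b,\xi_c)^{p-1}
\]
whenever the vertices $a,b,c$ are distinct.
\end{lem}

\begin{proof}
Extend scalars to $\overline\F_p$, and extend $R_a$ linearly. Let $L$ be the pullback to $\mathcal B$ of the hyperplane bundle of $\mathbf P(V)$. Then $L^2$ is equivariantly isomorphic to the anticanonical bundle $\omega_{\mathcal B}^{-1}$. For vectors $\eta,\eta'$ on the cone over $\mathcal B$ we thus have a section
\[
 \sigma_{\eta,\eta'}=\big((\eta,\cdot)(\cdot,\eta')\big)^{p-1}\in H^0(\mathcal B,\omega_{\mathcal B}^{1-p}).
\]

We use two standard facts. First, sections of $\omega_{\mathcal B}^{1-p}$ correspond canonically to $p^{-1}$-linear endomorphisms of the structure sheaf. If the section is $f\,(dy_1\wedge\cdots\wedge dy_N)^{1-p}$ on our open cell, the endomorphism sends $1$ to $(R_af)^{1/p}$ \cite[Section 1.3]{BK05}. Second, $\sigma_{e_-,e_+}$ is a nonzero multiple of a Frobenius splitting of $\mathcal B$, so its endomorphism does not kill $1$ (\cite{MR85}; \cite[Section 2.3]{BK05}).

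On the open cell, $\xi_a$ and $dy_1\wedge\cdots\wedge dy_N$ each trivialize $\omega_{\mathcal B}$. The two trivializations differ by a constant, since an affine space has only constant units. Regular functions on $\mathcal B$ are constant, so by the first fact
\[
 \beta(\eta,\eta')=R_a\Big(\big((\eta,\xi_a)(\xi_a,\eta')\big)^{p-1}\Big)
\]
is a scalar. The function $\beta$ is $\widetilde G$-invariant and homogeneous of degree $p-1$ in each argument. So is $(\eta,\eta')^{p-1}$. The pairs of opposite flags form a dense orbit in $\mathcal B\times\mathcal B$, and hence $\beta(\eta,\eta')=\gamma_a(\eta,\eta')^{p-1}$ with $\gamma_a=\beta(e_-,e_+)\in\F_p$. By the second fact, $\gamma_a\ne0$. Now take $\eta=\xi_b$ and $\eta'=\xi_c$.
\end{proof}

\subsection{Construction of the form}
For $w\in F_s$ define
\[
 X_w=\{x\in G^s:\ w(x)\in G^\circ\}.
\]
This is a smooth affine open subvariety of $G^s$ containing the identity.

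\begin{prop}\label{form.prop}
If $w\in F_s$ is admissible, then $X_w$ carries a regular form $\theta$ of top degree, defined over $\F_p$, such that $C^n\theta\ne0$ for all $n\ge0$.
\end{prop}

\begin{proof}
Take $v_0,\ldots,v_m$ from Lemma~\ref{ear.lem} and set
\begin{equation}\label{psi}
 \psi=\frac{\Delta(v_0[M])\ \tr v_1[M]\cdots\tr v_m[M]}{\Delta(w[M])}\ \nu(M_1)\cdots\nu(M_s).
\end{equation}
By part (i) of that lemma, $\psi$ is homogeneous of degree zero in each $M_i$. It is therefore independent of the lifts, and it defines a regular function on $X_w$. Let $\omega$ be the invariant volume form on $G^s$, normalized so that $\omega=t_1^{2\rho}\cdots t_s^{2\rho}\,\varpi$ on $(G^\circ)^s$. Put $\theta=\psi\,\omega$.

By (\ref{lift}), the factors $\nu(M_i)$ cancel the factors $t_i^{2\rho}$. Thus $\theta=\varphi\,\varpi$, where $\varphi$ is the fraction in (\ref{psi}). Lemma~\ref{lead.lem} and Lemma~\ref{ear.lem}(ii) show that $\varphi\in\OO$ and
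\[
 \bar\varphi=\pm\frac{[\Gamma']}{[\Gamma(w)]}
 =\pm\prod_{j=1}^{2s}\varphi_j,\qquad
 \varphi_j=\frac{(\xi_{b_j},\xi_{c_j})}{(\xi_{b_j},\xi_{h_j})(\xi_{h_j},\xi_{c_j})}.
\]
In particular $\bar\varphi\ne0$.

By Lemma~\ref{flag.lem}, $R_{h_j}(\varphi_j^{1-p})=\gamma_{h_j}$. The factors $\varphi_1,\ldots,\varphi_{j-1}$ do not involve the coordinates of $\xi_{h_j}$, and no factor involves the torus coordinates. Applying $R_{h_{2s}},\ldots,R_{h_1}$ in this order, we find that $R(\bar\varphi^{\,1-p})=\gamma$, where $\gamma=\prod_a\gamma_a\in\F_p^\times$. Hence
\[
 \tau(\bar\varphi)=\bar\varphi\ \tau(\bar\varphi^{\,1-p})=\gamma\,\bar\varphi .
\]
By Lemma~\ref{comm.lem}, the leading term of $\tau^n(\varphi)$ is $\gamma^n\bar\varphi\ne0$. The proposition now follows from (\ref{cartier}).
\end{proof}

\section{Denominators of word measures}\label{den.sec}

\subsection{Counting points modulo $p$}
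For a variety $X$ over $\F_q$, write
\[
 Z(X/\F_q,z)=\exp\sum_{j\ge1}|X(\F_{q^j})|\,\frac{z^j}{j}\ \in\ 1+z\Z[[z]].
\]
We use the following case of the trace formula of \cite{And00}.

\begin{thm}[Anderson]\label{anderson.thm}
Let $X$ be a smooth affine variety of pure dimension $n$ over $\F_q$, where $q=p^e$. Let $\kappa=C^e$, an $\F_q$-linear operator on $\Omega^n(X)$. There is a finite-dimensional $\kappa$-stable subspace $\Lambda\subset\Omega^n(X)$ into which each form is carried by some power of $\kappa$, and
\[
 Z(X/\F_q,z)^{(-1)^{n-1}}\equiv\det(1-z\kappa\,|\,\Lambda)\pmod p .
\]
\end{thm}

Let $v_p$ be the $p$-adic valuation. From now on $q_0>1$ denotes any fixed power of $p$.

\begin{prop}\label{count.prop}
Let $w\in F_s$ be admissible, and set $n_w(q)=|X_w(\F_q)|$.
\begin{enumerate}
\item[(i)] $\displaystyle\liminf_{j\to\infty}\ v_p\big(n_w(q_0^j)\big)/j=0$.
\item[(ii)] Suppose $p$ exceeds a bound that depends only on $w$ and the root datum of $G$. Then there is $e_0\geq1$ such that $p\nmid n_w(p^e)$ whenever $e_0\mid e$.
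\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem~\ref{anderson.thm} to $X_w$ over $\F_q$. By Proposition~\ref{form.prop}, $\kappa$ is not nilpotent on $\Lambda$. Hence
\begin{equation}\label{notone}
 Z(X_w/\F_q,z)\not\equiv1\pmod p\qquad\text{for every power $q$ of $p$.}
\end{equation}

(i): If the lower limit were positive, then for a sufficiently large power $q$ of $q_0$ we would have $p^{2j}\mid n_w(q^j)$ for all $j\ge1$. Since $2j-v_p(j)\ge2$, the logarithm of $Z(X_w/\F_q,z)$ would lie in $p^2\Z_p[[z]]$. This contradicts (\ref{notone}).

(ii): Take $q=p$, and let $d\ge1$ be the degree of $\det(1-zC\,|\,\Lambda)$. The variety $X_w$ is the reduction of an affine scheme of finite type over $\Z$ that depends only on $w$ and the root datum. So the sum of its compactly supported $\ell$-adic Betti numbers has a bound $B$ independent of $p$ \cite{Kat01}. Thus $Z(X_w/\F_p,z)$ is a quotient of two polynomials in $1+z\Z[z]$ of degree at most $B$. Reducing modulo $p$ gives $d\le B$.

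Taking logarithmic derivatives in Theorem~\ref{anderson.thm}, we get
\[
 n_w(p^e)\equiv\pm\tr(C^e\,|\,\Lambda)\pmod p .
\]
Let $e_0$ be a common multiple of the orders of the nonzero eigenvalues of $C$ on $\Lambda$. For $e_0\mid e$ the trace equals $d$, which is nonzero modulo $p$ when $p>B$.
\end{proof}

\subsection{The denominator formula}
For each $q$, let $G_q$ be the quotient of $G(\F_q)$ by any subgroup contained in the centre of $G$. The $p$-part of $|G_q|$ is $q^N$. The set $G^\circ(\F_q)$ is stable under the centre, so for $w\in F_s$ the number
\begin{equation}\label{prob}
 P_w(q)=\frac{n_w(q)}{|G(\F_q)|^{s}}
\end{equation}
is the $\mu_{w,G_q}$-measure of the image of $G^\circ(\F_q)$.

\begin{dfn}
For $\w\in F^k$, let $D_\w(q)$ be the least power of $p$ such that $D_\w(q)\,\mu_{\w,G_q}(g)$ is $p$-integral for all $g\in G_q^k$.
\end{dfn}

\begin{thm}\label{main.thm}
Let $\w$ be any tuple of elements of $F$. Then $D_\w(q)\le q^{Ns(\w)}$ for all $q$, and
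\[
 \limsup_{q=q_0^j\to\infty}\ \frac{\log D_\w(q)}{\log q}=N\,s(\w).
\]
If $p$ is large in terms of $\w$ and the root datum of $G$, then $D_\w(q)=q^{Ns(\w)}$ for all $q=p^e$ with $e$ sufficiently divisible.
\end{thm}

\begin{proof}
The inequality follows from (\ref{upper}). Put $s=s(\w)$. There is nothing more to prove if $s=0$. Otherwise, by Lemma~\ref{adm.lem}, we may assume that the entries of $\w$ lie in $F_s$ and that some word $h$ in these entries is admissible in $F_s$.

The measure $\mu_{h,G_q}$ is an image of $\mu_{\w,G_q}$. Hence $P_h(q)$ is a sum of values of $\mu_{\w,G_q}$, and $D_\w(q)P_h(q)$ is $p$-integral. By (\ref{prob}),
\[
 v_p\big(D_\w(q)\big)\ \ge\ Ns\,v_p(q)-v_p\big(n_h(q)\big).
\]
Both remaining assertions follow from Proposition~\ref{count.prop}.
\end{proof}

\begin{cor}\label{div.cor}
Let $\w\in F_r^k$ and $0\le m\le r$. The following are equivalent:
\begin{enumerate}
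\item[(i)] The entries of $\w$ lie in a free factor of rank $r-m$.
\item[(ii)] For every finite group $S$, the size of each fibre of $\w:S^r\to S^k$ is divisible by $|S|^m$.
\item[(iii)] For all large powers $q$ of $q_0$, the size of each fibre of $\w:G_q^r\to G_q^k$ is divisible by $q^{Nm}$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{upper}), (i) implies (ii), and (ii) clearly implies (iii). Condition (iii) gives $D_\w(q)\le q^{N(r-m)}$, so $s(\w)\le r-m$ by Theorem~\ref{main.thm}.
\end{proof}

\section{Measure-preserving words}\label{pres.sec}

\subsection{Reductive groups}
A primitive word and its proper powers have the same value of $s$. The probability $P_w(q)$ tells them apart.

\begin{prop}\label{prim.prop}
A word $w\ne1$ is primitive if and only if $P_w(q)$ is $p$-integral for all large powers $q$ of $q_0$.
\end{prop}

\begin{proof}
If $\mu_{w,G_q}$ is uniform, as it is for primitive $w$, then
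\begin{equation}\label{unif}
 P_w(q)=\frac{q^{2N}\,|T(\F_q)|}{|G(\F_q)|},
\end{equation}
which is $p$-integral. If $w$ is not primitive, we may assume by Lemma~\ref{adm.lem} that it is admissible in $F_s$, with $s\ge1$. Then $P_w(q)$ is $p$-integral only when $q^{Ns}$ divides $n_w(q)$. By Proposition~\ref{count.prop}(i), this fails for infinitely many powers $q$ of $q_0$.
\end{proof}

\begin{thm}\label{pres.thm}
Suppose $\mu_{\w,G_q}$ is uniform for all large powers $q$ of $q_0$. Then $\w$ is part of a basis of $F$.
\end{thm}

\begin{proof}
For each $u\in F_k$, the words $u$ and $u(w_1,\ldots,w_k)$ induce the same measure on $G_q$ for all large powers $q$ of $q_0$. By Theorem~\ref{main.thm} they have the same value of $s$. In particular, if $u\ne1$ then $u(w_1,\ldots,w_k)\ne1$. So $w_1,\ldots,w_k$ is a basis of the subgroup $H$ that it generates.

By Proposition~\ref{prim.prop}, every primitive element of $H$ is primitive in $F$. A theorem of Ascari \cite[Theorem 3]{Asc21} states that a finitely generated subgroup with this property is a free factor.
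\end{proof}

One can also vary the characteristic instead of the degree.

\begin{cor}\label{primes.cor}
Let $G$ be a split reductive group scheme over $\Z$ that is not a torus. If a word $w\in F_r$ is uniformly distributed on $G_p$ for a set of primes $p$ of density one, then $w$ is primitive.
\end{cor}

\begin{proof}
Clearly $w\neq1$. The schemes $X_w\subset G^r$ and $G^\circ\times G^{r-1}$ have the same number of $\F_p$-points for these primes. Two schemes of finite type over $\Z$ with this property have the same number of $\F_{p^e}$-points for all large $p$ and all $e$ \cite[Theorem 1.3]{Ser12}. So (\ref{unif}) holds for all powers of some prime, and Proposition~\ref{prim.prop} applies.
\end{proof}

\begin{rem}
No fixed density less than one would suffice in Corollary~\ref{primes.cor}. For an odd prime $\ell$, the word $x_1^\ell$ is uniformly distributed on $\PSL_2(\F_p)$ whenever $p\not\equiv0,\pm1\pmod\ell$, and these primes have density $1-2/(\ell-1)$. Also, Theorem~\ref{pres.thm} does not extend to all twisted families. The Suzuki groups have order prime to $3$, so $x_1^3$ is uniformly distributed on all of them.
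\end{rem}

\subsection{Connected linear algebraic groups}
We now determine all the connected groups for which the conclusion of Theorem~\ref{pres.thm} holds.

\begin{thm}\label{solv.thm}
For a connected linear algebraic group $\mathcal G$ over $\F_{q_0}$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\mathcal G$ is not solvable.
\item[(ii)] In every finitely generated free group, a tuple that is uniformly distributed on $\mathcal G(\F_q)$ for all powers $q$ of $q_0$ is part of a basis.
\end{enumerate}
\end{thm}

\begin{proof}
(i) $\Longrightarrow$ (ii): The quotient $G$ of $\mathcal G$ by its unipotent radical is reductive and is not a torus. After replacing $q_0$ by a power, we may assume that $G$ is split, and hence defined over $\F_p$. The map $\mathcal G(\F_q)\to G(\F_q)$ is onto by Lang's theorem. So the tuple is uniformly distributed on $G(\F_q)$, and Theorem~\ref{pres.thm} applies.

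(ii) $\Longrightarrow$ (i): If $\mathcal G$ is solvable, it satisfies a nontrivial law $v\in[F_2,F_2]$. Then $x_1v^n$ is uniformly distributed on every $\mathcal G(\F_q)$. Primitive elements of $F_2$ with the same image in $\Z^2$ are conjugate \cite{Nie17}. The cyclic length of $x_1v^n$ tends to infinity with $n$, so for large $n$ this word is not conjugate to $x_1$. Hence it is not primitive.
\end{proof}

\subsection{The case of $\SL_2$}
Here $V$ is the standard representation, the bilinear form is the determinant, and $\Delta$ is the upper left entry of a matrix. Lemma~\ref{flag.lem} reduces to the observation that the coefficient of $y^{p-1}$ in $(y-b)^{p-1}(y-c)^{p-1}$ is
\[
 \sum_{i=0}^{p-1}\binom{p-1}{i}^2b^ic^{p-1-i}=(b-c)^{p-1}.
\]
Let $\Phi_w(q)$ be the expected number of fixed points on $\mathbf P^1(\F_q)$ of the value of $w$ at independent uniform elements of $\SL_2(\F_q)$.

\begin{thm}
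A word $w$ is primitive if and only if $\Phi_w(q)=1$ for all large powers $q$ of $q_0$.
\end{thm}

\begin{proof}
A matrix lies outside $G^\circ$ exactly when it sends $[1:0]$ to $[0:1]$. The word measure is invariant under conjugation, and the action on $\mathbf P^1(\F_q)$ is doubly transitive. Therefore
\[
 1-P_w(q)=\frac{q+1-\Phi_w(q)}{q(q+1)} .
\]
If $\Phi_w(q)=1$, then $w\ne1$ and $P_w(q)=q/(q+1)$, so Proposition~\ref{prim.prop} applies. The converse is Burnside's lemma.
\end{proof}

\begin{exa}
For $w=[x_1,x_2]$ the graph $\Gamma(w)$ is a path from $0$ to $\infty$. There is one ear, the only auxiliary word is the empty word, and $\theta=\omega/w_{11}$. Frobenius's formula for commutators gives $\Phi_w(q)=1+1/q$. Hence
\[
 P_w(q)=\frac{q^2-q+1}{q^2}\qquad\text{and}\qquad D_w(q)=q^2
\]
for every $q$, in agreement with $s(w)=2$.
\end{exa}

\end{document}
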